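\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Pj}{\mathbb{P}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hur}{\mathcal{H}}
\newcommand{\LH}{\mathcal{LH}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Ybar}{\overline{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
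\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1.}\ }

\begin{document}

\title[Logarithmic Hurwitz Spaces of Arbitrary Degree]{Logarithmic Hurwitz Spaces of Arbitrary Degree and the Ramification of Their Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $d\ge p$, we compactify the Hurwitz stacks of degree $d$ covers of the projective line by proper log smooth Deligne--Mumford stacks over which the universal cover extends. The base is the ring of integers of a finite extension of $\Q_p$ whose upper ramification breaks are at most $\lfloor\log_p d\rfloor-1+\frac1{p-1}$. This bound does not depend on the number of branch points, and we prove that it is optimal for every $d\geq 2p$. In particular, in these degrees the space of simply branched covers has no log smooth compactification over $\Z_{(p)}$, even if $p^2\nmid d$. The existence theorem extends to covers of any fixed hyperbolic curve with good reduction.
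\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cover of curves of degree $d<p$ in characteristic $0$ has tame reduction at $p$, and in these degrees admissible covers give a log smooth compactification of the Hurwitz space over $\Z_{(p)}$ \cite{HM82,Moc95}. From $d=p$ on, the reduction can be wild or inseparable. Proper moduli spaces that allow such reductions were constructed in \cite{AO98,BW04,Mau05,AR12}. Using the lifting theorem of Brezner and Temkin \cite{BT20}, Hippold \cite{Hip26a} defined a logarithmic Hurwitz space in degree $p$. He proved that its special fiber is equidimensional, and that for double covers of the projective line it is log smooth over $\Z_{(2)}$. He expects the same in higher genus and in all degrees not divisible by $p^2$. A step towards higher genus is taken in \cite{Hip26b}.

This paper treats covers of the projective line of all degrees. Fix $A=(h,N,d,\Lambda)$ with $N\geq3$. Let $\Hur_A$ be the stack over $\Q$ of degree $d$ covers of a smooth $N$-marked rational curve by a smooth connected curve of genus $h$, \'etale away from the markings. As in \cite{Hip26a}, all preimages of markings are marked, and $\Lambda$ lists their multiplicities. For a finite extension $K/\Q_p$, let $\br(K/\Q_p)\geq 0$ be the last upper ramification break of its Galois closure. It vanishes exactly if $K$ is tamely ramified. We put
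\[
c(d)=\lfloor\log_p d\rfloor+\frac1{p-1}.
\]
By a log smooth compactification we mean a proper log smooth Deligne--Mumford stack whose logarithmic structure is trivial exactly on the given stack. Our main result is the following.

\begin{theoremA}
For every $A$ with $d\geq p$ there is a finite extension $K/\Q_p$ with
\[
\br(K/\Q_p)\leq c(d)-1
\]
such that $\Hur_{A,K}$ has a log smooth compactification $\LH_A$ over $\OO_K$. Its special fiber is reduced and of pure dimension $N-3$. The universal cover extends to a finite morphism $f:C\to D$ of log curves over $\LH_A$, and the trace form identifies $\omega_f^{log}$ with $\OO_C(\delta)$ for a piecewise linear function $\delta$.
\end{theoremA}

Theorem~\ref{thm:main} proves this more generally for covers of a fixed hyperbolic curve of any genus with good reduction. The ramification of the base cannot be lowered, whichever compactification is chosen.

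\begin{theoremB}
Let $d\geq2p$, let $A$ describe simply branched covers of degree $d$ and any genus $h\geq0$, and let $K/\Q_p$ be finite. If some dense open substack of $\Hur_{A,K}$ has a log smooth compactification over $\OO_K$, then
\[
\br(K/\Q_p)\geq c(d)-1 .
\]
\end{theoremB}

So $c(d)-1$ is the exact amount of ramification needed in every degree $d\geq2p$. It is positive. Hence the expectation of \cite{Hip26a} fails over $\Z_{(p)}$, for instance for $d=2p$ with $p$ odd and for $d=6$ with $p=2$.

Three limitations should be noted. For $p\leq d<2p$ we do not claim that the bound is optimal, and for $d=p=2$ it is not, by \cite{Hip26a}. We do not treat targets of positive genus that vary in moduli. Finally, boundary points of $\LH_A$ may have more automorphisms than the covers they carry, so for $d=p$ our stack is in general not the one of \cite{Hip26a}.

The construction of $\LH_A$ follows Mochizuki \cite{Moc99} and Saito \cite{Sai04}, who compactify iterated fibrations in hyperbolic curves when the residue characteristic is large. We avoid that hypothesis by keeping the auxiliary level structures as a stack structure, in the spirit of de Jong's Galois alterations \cite{dJ97}. This alone says nothing about $K$, since the degrees of the auxiliary covers grow at every stage. The main point is that their \emph{depth}, which measures the radius of the discs over which they split, does not grow, and that depth controls ramification. Splitting radii were studied by Dwork--Robba \cite{DR79} and L\"utkebohmert \cite{Lut93}. Our bound is numerically Fontaine's bound for finite flat group schemes over $\Z_p$ killed by $p^{\lfloor\log_pd\rfloor}$ \cite{Fon85}. We adapt his idea of correcting approximate lifts, together with the description of ramification by discs from \cite{Del84,AS02}. For three-point covers, the ramification of the field of moduli was bounded by Wewers \cite{Wew03} when $p$ divides the order of the monodromy group once, and by Obus \cite{Obu} for classes of groups with cyclic Sylow subgroups. Wildly ramified fields of moduli occur among known examples of dessins \cite{LZ04}.

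\subsection{Outline}
Section~\ref{sec:prelim} collects facts on log curves, Hurwitz spaces and ramification. In Section~\ref{sec:moduli} we construct $K$ and $\LH$ and prove log smoothness. Section~\ref{sec:depth} introduces the depth and deforms covers of bounded depth in a geometric and in an arithmetic direction. In Section~\ref{sec:bound} we deduce Theorem A. Section~\ref{sec:example} studies simply branched covers and proves Theorem B.

\section{Preliminaries}\label{sec:prelim}

Valuations are normalized by $v(p)=1$. We fix a prime $\ell\geq3$ different from $p$, and a finite extension $F/\Q_p$ of ramification index $e$ that contains $\mu_\ell$. The last condition only costs an unramified extension.

\subsection{Log Curves}
Logarithmic structures are fine and saturated, and discrete valuation rings carry the standard one. The \emph{interior} $S^\circ$ of a log scheme or log stack $S$ is the locus where its logarithmic structure is trivial. A log regular scheme is normal, its logarithmic structure consists of the functions invertible on the interior, and a log smooth scheme over it is again log regular \cite[4.1, 11.6, 8.2]{Kat94}.

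\begin{definition}
Let $K/\Q_p$ be finite. A \emph{log smooth compactification} of a stack $\mathcal U$ over $K$ is a proper Deligne--Mumford log stack, log smooth over $\OO_K$, with interior $\mathcal U$.
\end{definition}

Allowing fine logarithmic structures would not change Theorem B, because saturation is finite, log \'etale and an isomorphism on the interior.

\begin{definition}
Let $S$ be a normal noetherian scheme or Deligne--Mumford stack over $F$. A \emph{hyperbolic curve} $\pi:V\to S$ is the complement of a finite \'etale divisor, the \emph{cusps}, in a smooth proper curve, such that all connected components of the geometric fibers of $V$ have negative Euler characteristic. It is \emph{split} if $R^0\pi_*\Z/\ell$ and $R^1\pi_*\Z/\ell$ are constant on each connected component of $S$.
\end{definition}

These sheaves are always locally constant and commute with base change, and a finite \'etale cover of a hyperbolic curve is a hyperbolic curve \cite[Exp.~XIII]{SGA1}. Over a connected base, a split curve is a disjoint union of curves with geometrically connected fibers. For each of them, consider the exact sequence
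\[
0\to\Pic^0[\ell]\to R^1\pi_*\mu_\ell\to(\Z/\ell)^{\{\text{cusps}\}}\xrightarrow{\ \Sigma\ }\Z/\ell .
\]
As $\ell\geq3$, a nontrivial permutation acts nontrivially on $\ker\Sigma$. So $\Pic^0[\ell]$ is constant and the cusps are sections. Therefore the following theorem applies to split curves, one component at a time. It is due to Mochizuki \cite[Theorems A and 6.1]{Moc99}, after de Jong--Oort \cite{dJO97}.

\begin{theorem}\label{thm:ext}
Let $S$ be a log regular scheme on which $\ell$ is invertible. A smooth $r$-marked curve of genus $g$ over $S^\circ$ with $2g-2+r>0$ and constant $\Pic^0[\ell]$ extends to a stable marked curve over $S$.
\end{theorem}

The extension is unique up to unique isomorphism, since $S$ is normal. A marked nodal curve over $S$ that is smooth over $S^\circ$ is a log curve, whose interior is the complement of the markings over $S^\circ$ \cite[Exp.~VI, 1.9]{ILO14}. In particular it is log smooth over $S$ and log regular.

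We also need quotients; compare \cite[Section 4]{dJ97}.

\begin{lemma}\label{lem:quot}
Let $S$ be proper and log smooth over a complete discrete valuation ring with perfect residue field. Let $\cC\to S$ be a disjoint union of stable marked curves, smooth over $S^\circ$. Let a finite group $G$ act on $\cC$ over $S$, permuting the markings and acting freely on $\cC^\circ$. Then $\cC/G$, marked by the images of the markings, is a marked nodal curve over $S$, possibly with disconnected fibers.
\end{lemma}

\begin{proof}
Invariants commute with flat base change, so we may work over the completed strict henselization $R$ of $S$ at a closed point. It is normal. Let $G_x$, of order $m$, be the stabilizer of a closed point $x$ of the fiber. If $x$ is smooth with completed local ring $R[[y]]$, put $R'=R[[\prod_{\gamma\in G_x}\gamma y]]$.

Let $x$ be a node with ring $R[[y,z]]/(yz-\epsilon)$. An element $\gamma\in G_x$ respects the logarithmic structure, so up to units it preserves or exchanges $y$ and $z$. In the second case $y-\gamma y$ cuts out a finite flat scheme of degree two over $R$. Its generic fiber consists of fixed points in the interior, which is excluded. So the norms $y'$ and $z'$ are unit multiples of $y^m$ and $z^m$, and we put $R'=R[[y',z']]/(y'z'-\epsilon^m)$.

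In both cases $R'$ is normal and consists of invariants. The local ring is finite over $R'$ of generic rank $m$, as one sees on a branch of the closed fiber. Hence $R'$ is the ring of invariants.
\end{proof}

\subsection{Hurwitz Spaces in Characteristic $0$}\label{ssec:hur}
Let $U$ be a geometrically connected hyperbolic curve over $F$ with good reduction, that is, the generic fiber of the complement of disjoint sections in a smooth proper curve over $\OO_F$. Let $X_i\subset U^i$ be the space of $i$ distinct ordered points, so that $X_0=\Spec F$. Forgetting the last point makes $X_{i+1}\to X_i$ a hyperbolic curve. We fix $n\geq0$ and $d\geq p$. In Sections~\ref{sec:moduli} to~\ref{sec:bound}, \emph{cover} means finite \'etale cover.

\begin{definition}
The \emph{Hurwitz stack} $\Hur$ assigns to $S\to X_n$ the finite \'etale covers of degree $d$ of $X_{n+1}\times_{X_n}S$ with geometrically connected fibers over $S$, together with a numbering of their cusps.
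\end{definition}

The morphism $\Hur\to X_n$ is proper and \'etale: \'etale locally on $X_n$, it is a finite union of classifying stacks of finite groups. For $U=\Pj\setminus\{0,1,\infty\}$ and $n=N-3$ we have $X_n=\mathcal M_{0,N}$, and $\Hur_{A,F}$ is open and closed in $\Hur$.

\subsection{Ramification Breaks}
Let $G_F^u$ be the upper ramification groups of $\Gal(\overline F/F)$, numbered as in \cite{Ser79}.

\begin{definition}
For a finite extension $K/F$ we put $\br(K/F)=\inf\{u\geq0: G_F^u\text{ fixes }K\}$. For $c\geq1$, let $F_c\subset\overline F$ be the field fixed by all $G_F^u$ with $u>ec-1$.
\end{definition}

Thus $K\subset F_c$ if and only if $\br(K/F)\leq ec-1$. The number $\br(K/F)$ is unchanged by tame extensions of $K$ and by unramified extensions of $F$. We use two standard formulas, see \cite[IV, \S3, Lemma 3]{Ser79} and \cite[Lemma 6.6]{AS02}.

\begin{lemma}\label{lem:breaks}
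\begin{enumerate}
\item Let $L/F$ be a totally ramified finite Galois extension with group $G$ and uniformizer $\pi$, and let $u>0$. There is an integer $j\geq1$ such that $\sigma\pi\equiv\pi \bmod\pi^{j+1}$ for all $\sigma\in G^u$, and
\[
\sum_{\gamma\in G}\min\bigl(v(\pi^{j+1}),v(\gamma\pi-\pi)\bigr)\geq\frac{u+1}e .
\]
The same holds over the completed maximal unramified extension of $F$.
\item If $\alpha$ is a root of an Eisenstein polynomial $\Phi$ of degree $>1$ over $\Q_p$, and $\alpha'$ runs through the other roots, then
\[
\br(\Q_p(\alpha)/\Q_p)=v(\Phi'(\alpha))+\max_{\alpha'}v(\alpha-\alpha')-1 .
\]
\end{enumerate}
\end{lemma}

In (1), the sum is $(\varphi(j)+1)/e$ for the Herbrand function $\varphi$, and one takes $j=\lceil\varphi^{-1}(u)\rceil$.

\section{The Moduli Space $\LH$}\label{sec:moduli}

\subsection{Definition and Representability}
Let $\mathcal F$ be a locally constant sheaf of finite sets on a noetherian stack $T$. After adding trivial sheets, all stalks have the same cardinality $m$. We write $\Fr(\mathcal F)\to T$ for the $S_m$-torsor of numberings of $\mathcal F$. It is trivial over a connected $T$-scheme exactly if $\mathcal F$ is constant there. For a hyperbolic curve $\pi:V\to T$ we put
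\[
\Fr(V/T)=\Fr(R^0\pi_*\Z/\ell\sqcup R^1\pi_*\Z/\ell).
\]
The curve $V$ becomes split over this torsor.

Let $\widehat C\to X_{n+1}\times_{X_n}\Hur$ be the $S_d$-torsor of numberings of the sheets of the universal cover. It is a hyperbolic curve over $\Hur$. We put $Z=\Fr(\widehat C/\Hur)$ and denote the group of this torsor by $\Delta$.

\begin{lemma}
$Z$ is a scheme, finite and \'etale over $X_n$.
\end{lemma}

\begin{proof}
As $Z\to X_n$ is proper and \'etale, it suffices to exclude automorphisms of geometric points. Such an automorphism has finite order, preserves each component of the fiber of $\widehat C$, and acts trivially on its $H^1(\Z/\ell)$. Since $\ell\geq3$, it acts trivially on $H^1(\Z_\ell)$. Its Lefschetz number on each component is then negative, so it is the identity.
\end{proof}

We now forget the branch points one at a time, setting
\[
Z_n=\Fr(Z)\to X_n,\qquad Z_{i-1}=\Fr(Z_i/X_{i-1})\to X_{i-1}\quad(1\leq i\leq n).
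\]
Here $Z$ is regarded as a sheaf on $X_n$, and $Z_i$ as a hyperbolic curve over $X_{i-1}$. Let $\Delta_i$ be the group of $Z_i\to X_i$.

\begin{definition}\label{def:K}
The field $K$ is the splitting field of the finite \'etale $F$-scheme $Z_0$. We put
\[
Y_0=\Spec K,\qquad Y_i=Z_i\times_{X_{i-1}}Y_{i-1},\qquad Y=Z\times_{X_n}Y_n .
\]
\end{definition}

Then $Y_i\to X_{i,K}$ is a torsor under $\Gamma_i=\Delta_i\times\dots\times\Delta_1$, and $Y\to\Hur_K$ is a torsor under $\Gamma=\Delta\times\Gamma_n$. Since $Y_{i-1}\to X_{i-1}$ factors through $Z_{i-1}$, the curve $Y_i\to Y_{i-1}$ is split. Since $Y_n\to X_n$ factors through $Z_n$, the cover $Y\to Y_n$ is trivial.

Start with $\Ybar_0=\Spec\OO_K$. By Theorem~\ref{thm:ext}, we obtain inductively a stable model $\Ybar_i\to\Ybar_{i-1}$ of $Y_i\to Y_{i-1}$, and $\Ybar_i$ is log regular with interior $Y_i$. By uniqueness, the action of $\Gamma_i$ extends to $\Ybar_i$. Let $\Ybar\to\Ybar_n$ be the trivial cover extending $Y\to Y_n$. It carries an action of $\Gamma$.

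\begin{definition}
The \emph{logarithmic Hurwitz space} is the log stack $\LH=[\Ybar/\Gamma]$ over $\OO_K$.
\end{definition}

\subsection{First Properties of $\LH$}

\begin{theorem}\label{thm:smooth}
$\LH$ is a log smooth compactification of $\Hur_K$. Its special fiber is reduced and of pure dimension $n$. The universal cover extends to a finite morphism $f:C\to D$ of log curves over $\LH$. The divisor of the trace form, a section of $\omega_f^{log}=(f^*\Omega_D^{log})^\vee\otimes\Omega_C^{log}$, is given by a global section $\delta$ of $\overline M_C$.
\end{theorem}

\begin{proof}
Each $\Ybar_i\to\Ybar_{i-1}$ is projective, flat and log smooth, with geometrically reduced fibers of pure dimension one. The morphism $\Ybar\to\LH$ is finite, \'etale and strict. This proves the first two assertions.

The curve $\widehat C\times_{\Hur}Y$ is split over $Y$. Its stable model $\widehat{\cC}$ over $\Ybar$ carries commuting actions of $\Gamma$ and $S_d$. By Lemma~\ref{lem:quot},
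\[
\widehat{\cC}/S_{d-1}\to\widehat{\cC}/S_d
\]
is a finite morphism of marked nodal curves extending the universal cover. Their fibers are connected, because this holds over $Y$ and $\Ybar$ is normal. The morphism maps interior to interior, so it is logarithmic. It is $\Gamma$-equivariant, so it descends to $\LH$. Over $\Hur_K$ it is log \'etale. A local equation of the trace form $f^*\Omega_D^{log}\to\Omega_C^{log}$ is therefore invertible on the interior, and so is a section of $M_C$. The classes of these sections glue to $\delta$.
\end{proof}

On log regular schemes, $\LH$ has a simple modular description.

\begin{theorem}
Let $S$ be a log regular scheme over the log scheme $\Spec\OO_K$. Restriction identifies the log morphisms $S\to\LH$ over $\OO_K$ with those objects of $\Hur_K(S^\circ)$ for which the $\Gamma$-torsor $Y\times_{\Hur_K}S^\circ$ extends to an \'etale torsor over $S$.
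\end{theorem}

\begin{proof}
A log morphism $S\to\LH$ is a $\Gamma$-torsor $P\to S$ with an equivariant morphism $P\to\Ybar$ that sends $P^\circ$ to $Y$. Extensions of torsors and of morphisms from the interior are unique. As $P$ is log regular, it remains to show that every $P^\circ\to Y_i$ over $K$ extends to $P\to\Ybar_i$.

We may assume that $P$ is connected and, by induction, that $P\to\Ybar_{i-1}$ is given. The morphism $P^\circ\to Y_i$ is an additional marking on one component of the pulled back curve. By Theorem~\ref{thm:ext}, the curve with this marking has a stable model over $P$. Contracting it \cite{Knu83} gives the required section of $\Ybar_i\times_{\Ybar_{i-1}}P$.
\end{proof}

\section{Covers of Bounded Depth}\label{sec:depth}

From now on, $\Omega$ denotes a complete algebraically closed real valued extension of $F$. Radii are taken in $|\Omega^\times|$, and $c\geq1$ is a real number.

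\subsection{Definition and First Properties}

\begin{definition}
Let $V$ be a smooth curve over $\Omega$. A cover of $V$ has \emph{depth at most $c$} if the following holds. For every complete algebraically closed extension $\Omega'/\Omega$, every open immersion of the disc $\{|x|<1\}$ into $V_{\Omega'}^{an}$ and every $s<|p|^c$, the cover is trivial over $\{|x|\leq s\}$.
\end{definition}

\begin{lemma}\label{lem:closed}
Covers of depth at most $c$ are stable under fiber products, subcovers and quotients, hence under Galois closure. If $W\to V$ has depth at most $c$ and $W'\to W$ is a $\Z/\ell$-torsor, then $W'\to V$ has depth at most $c$.
\end{lemma}

\begin{proof}
The first assertion is clear. On a closed disc, line bundles are trivial and units are $\ell$-th powers, so $\Z/\ell$-torsors are trivial. This gives the second.
\end{proof}

The next lemma is an explicit form of the splitting theorem of \cite{Lut93}. The proof is Dwork's transfer from the generic point.

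\begin{lemma}\label{lem:degree}
A cover of degree $d$ has depth at most $c(d)$.
\end{lemma}

\begin{proof}
Put $\nu=\lfloor\log_pd\rfloor$. After shrinking the disc slightly and rescaling, we are given a finite \'etale algebra $B$ of rank $d$ over $\Omega\langle x\rangle$. The derivation $\partial=d/dx$ extends to $B$. We claim that
\begin{equation}\label{eq:der}
\|\partial b\|\leq|p|^{-\nu}\|b\|\qquad(b\in B)
\end{equation}
for the supremum norm. This norm is the maximum over the points above the Gauss point. So it suffices to bound $\partial$ on an extension $E_2$ of degree at most $d$ of the completed residue field $E_0$ of the Gauss point.

On $E_0$ the operator $\partial$ has norm at most $1$. The same holds on the maximal unramified subextension $E_1$ of $E_2$. The field $E_0$ is stable \cite[5.3.2]{BGR84} and has divisible value group. Hence $q=[E_2:E_1]$ is the degree of the residue extension, which is purely inseparable, and $q$ divides $p^\nu$. The residue fields are function fields in one variable over a perfect field, so this extension is simple. Let $y$ lift a generator, and let $\Phi$ be its minimal polynomial over $E_1$. Then $\Phi$ has integral coefficients, and $1,y,\dots,y^{q-1}$ is an orthonormal basis. Therefore $\Phi'(y)=qy^{q-1}+\cdots$ has norm at least $|q|$. Differentiating $\Phi(y)=0$ gives $|\partial y|\leq|q|^{-1}$, which proves \eqref{eq:der}.

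As $|k!|\geq|p|^{k/(p-1)}$, we get $\|\partial^kb/k!\|\leq|p|^{-kc(d)}\|b\|$. Taylor expansion at each of the $d$ points above $x=0$ therefore defines a section over $\{|x|\leq s\}$ for every $s<|p|^{c(d)}$.
\end{proof}

\subsection{Moving a Branch Point}
Let $V'$ be a smooth connected curve over $\Omega$ with an open disc $\{|x|<1\}\subset V'^{an}$, and let $V$ be the complement of the point $x=0$. Choose $r<1$ and $s<r|p|^c$. Let $B=\Spec\Omega\langle s^{-1}t\rangle$ be the closed disc of radius $s$, mapped to $V'$ by $x=t$. Let $\cV\subset V'\times B$ be the complement of the graph. Its fiber at $t=0$ is $V$.

\begin{theorem}\label{thm:geom}
Every cover $W\to V$ of depth at most $c$ extends to a cover of $\cV$ that is trivial along $\{b\}\times B$ for all $b\in V'(\Omega)$ outside $\{|x|\leq r\}$.
\end{theorem}

\begin{proof}
Let $W_0$ be the preimage of the circle $\{|x|=r\}$, let $h$ be a function on $W_0$, and let $\partial=d/dx$. Let $\xi$ be one of the finitely many Shilov points of $W_0$. After extending $\Omega$, it lifts to a rational point, whose image is the center of an open disc of radius $r$ in $V^{an}$. The cover is trivial over the concentric closed disc of radius $s$. Hence $|(\partial^kh/k!)(\xi)|\,s^k\to0$. Taking the maximum over $\xi$, we see that
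\[
h\mapsto\sum_k\frac{\partial^kh}{k!}\,t^k
\]
converges on $W_0\times B$. It defines an automorphism of $W_0\times B$ over $B$ that lifts $x\mapsto x+t$ and is the identity for $t=0$.

Let $f:\overline W\to\overline V$ be the morphism of smooth compactifications. Over the complement of $\{|x|<r\}$ in $\overline V$, take the constant family $f\times\mathrm{id}_B$. Over $\{|x|\leq r\}$, take the translated family $(w,t)\mapsto(f(w)+t,t)$. The automorphism above glues them to a finite morphism to $\overline V\times B$, which is algebraic by relative GAGA \cite{Kop74}. It is \'etale over $\cV$ and has the stated properties.
\end{proof}

\subsection{Moving the Uniformizer}
We now join a cover to its Galois conjugates by a family over a disc.

\begin{theorem}\label{thm:arith}
Let $V$ be a geometrically connected hyperbolic curve over $F$ with good reduction, and let $b\in V(F)$ be a point that does not reduce to a cusp. Every cover $W\to V_{\Cp}$ of depth at most $c$ descends to a cover of $V_{F_c}$ whose fiber over $b$ consists of rational points.
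\end{theorem}

\begin{proof}
We may assume that $W$ is connected and Galois. Let $\rho$ be the action of $\pi_1(V_{\Cp},b)=\pi_1(V_{\overline F},b)$ on the fiber $W_b$. We will show that $\rho$ is invariant under every $\sigma\in G_F^u$ with $u>ec-1$. Then $\rho$ extends to
\[
\pi_1(V_{F_c},b)=\pi_1(V_{\overline F},b)\rtimes\Gal(\overline F/F_c)
\]
with the second factor acting trivially, which is the assertion. Fix such $u$ and $\sigma$. As $\sigma$ lies in the inertia group, we may replace $F$ by the completion of its maximal unramified extension.

\step{Models}
Let $\cD_0$ be the smooth proper model of $V$ over $\OO_F$, marked by the cusps and by $b$. Mark the compactification of $W$ by all preimages of markings. Choose a finite Galois extension $L/F$, with uniformizer $\pi$, over which the cover, its Galois group and the markings are defined, and over which this marked curve has a stable model $\cC$. Enlarging $L$, we find an integer $m$ with
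\begin{equation}\label{eq:m}
c<v(\pi^m)<(u+1)/e .
\end{equation}
Let $\cD$ be the quotient of $\cC$ by the Galois group of the cover. By Lemma~\ref{lem:quot}, we obtain a finite morphism $f:\cC\to\cD$ of log curves over $\OO_L$.

\step{Taylor Series}
A \emph{coordinate} on a log curve is a local section $x$ of its logarithmic structure such that $\dlog x$ generates the log differentials. Coordinates exist \'etale locally, and a coordinate defines a log \'etale map to the logarithmic affine line. This has the following consequence. Let $g$ be a log morphism to the curve, and let $I$ be an ideal with respect to which the source of $g$ is complete. Then the log morphisms $g'$ that agree with $g$ modulo $I$ correspond bijectively to the elements $h\in I$, by $g'^*x=(1+h)\,g^*x$.

Choose coordinates $x$ on $\cD$ and $y$ on an affine \'etale chart $\Spec A_0$ of $\cC$. Let $\phi_w$ be the deformation of the identity of the chart with $\phi_w^*y=(1+w)y$. Taking $w$ to be a formal variable, we define a power series by
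\[
(f\circ\phi_w)^*x=(1+P_f(w))\,f^*x,\qquad P_f(w)=\sum_{k\geq1}\tau_kw^k\in A_0[[w]].
\]
Its formation commutes with base change. The coefficient $\tau_1$ is the trace form, so it is invertible in $A_0[1/p]$. We claim that
\begin{equation}\label{eq:star}
\lambda:=\pi^m/\tau_1\in A_0\qquad\text{and}\qquad\tau_k\lambda^k\in\pi^mA_0\quad\text{for all }k\geq1 .
\end{equation}
Since $A_0/\pi$ is reduced, it suffices to check the corresponding inequalities at each generic point $\xi$ of the special fiber. Over a suitable $\Omega$, the point $\xi$ is the reduction of a tautological rational point of $W$. The residue discs of this point and of its image are open unit discs, the second one lies in $V_\Omega^{an}$, and $f$ maps the first to the second by the series $P_f$ evaluated at $\xi$.

By \eqref{eq:m} and the depth hypothesis, $f$ has a section through our point over the closed disc of radius $|\pi^m|$. The section stays in the residue disc, because $f$ is finite and the closed disc is connected. It is injective and has derivative $1/\tau_1(\xi)$ at the origin. So it is an isomorphism onto the closed disc of radius $|\lambda(\xi)|$. Hence $|\lambda(\xi)|<1$, and $P_f$ is bounded by $|\pi^m|$ on that disc. This proves \eqref{eq:star}.

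\step{The Parameter Disc}
Let $\Phi$ be the minimal polynomial of $\pi$ over $F$, and choose $j$ as in Lemma~\ref{lem:breaks}(1). Put
\[
R=\OO_L\langle z\rangle,\qquad t=\pi+\pi^{j+1}z,\qquad E=\Phi(t)=\prod_{\gamma\in\Gal(L/F)}(t-\gamma\pi).
\]
Then $t$ is a unit multiple of $\pi$. By Lemma~\ref{lem:breaks}(1) and \eqref{eq:m},
\begin{equation}\label{eq:eta}
E=t^m\eta\qquad\text{with }\eta\in\pi R .
\end{equation}
We give $R$ the logarithmic structure with chart $1\mapsto t$. There is a strict homomorphism of $\OO_F$-algebras
\[
\iota:\OO_L\to R/E,\qquad\pi\mapsto t .
\]
Note that $\iota$ is not the inclusion of constants. Evaluation at $z=0$ and evaluation at $z_\sigma=(\sigma\pi-\pi)/\pi^{j+1}\in\OO_L$ both kill $E$ and $\eta$. Their composites with $\iota$ are the identity and $\sigma$, respectively.

\step{Lifting the Target}
Suppose that $\cD_0$ has genus $g_0$ and $r$ markings. Add $r'$ auxiliary sections to $\cD$ to make it stable. It becomes an $\OO_L$-point of the fiber $M$ of $\Mbar_{g_0,r+r'}\to\Mbar_{g_0,r}$ over $\cD_0$. As $\cD_0$ is smooth, $M$ is smooth over $\OO_F$ and its boundary has relative normal crossings. Choose formal coordinates on $M$ that include equations of the boundary branches. Lift their values to polynomials in $t$ over $\OO_F$, lifting a boundary value $\pi^a\cdot\text{unit}$ to $t^a\cdot\text{unit}$. Forgetting the auxiliary sections, we obtain a projective log curve $\cD_R$ over $R$ that lifts $\iota^*\cD$. Over $R[1/p]$ it is the constant marked curve $\cD_0$.

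\step{Lifting the Cover Locally}
We now work with $p$-adic formal schemes over $R$. By log smoothness \cite[3.11, 3.14]{Kat89}, an affine open part of $\iota^*\cC$ lifts to a formal log curve over $R$, uniquely up to isomorphism, and $\iota^*f$ lifts to a log morphism $g$ from this curve to $\cD_R$. We call such a pair a \emph{local lift}.

Let $A$ be the ring of a chart of a local lift. It is flat over $R$. Lift the coordinates and $\lambda$, keeping their names. The series $P_g$ lifts $P_f$. By \eqref{eq:star} and \eqref{eq:eta},
\[
Q(w)=t^{-m}P_g(\lambda w)
\]
lies in $A[[w]]$, and its linear coefficient lies in $1+\eta A$. So $Q$ has an inverse under composition and induces a bijection of $\eta A$. Put $J=\lambda\eta A$. It follows that
\begin{equation}\label{eq:newton}
P_g:J\to EA\quad\text{is bijective.}
\end{equation}
Moreover, $t^m$ is a unit multiple of $\lambda P_g'(0)$. In particular $EA\subset J\subset\pi A$. The element $\lambda\in A_0$ is independent of the coordinates up to a unit, so the ideals $J/EA$ form an ideal sheaf on $\iota^*\cC$ that does not depend on any choice.

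\step{Gluing}
We claim that on their common domain, two local lifts $g'$ and $g$ are related by a unique isomorphism over $\cD_R$ that is the identity modulo $J$. Because of the uniqueness, this can be checked on charts. Identify the two sources by an isomorphism that is the identity modulo $E$. Then $g'^*x=(1+h)g^*x$ with $h\in EA$. The automorphisms that are the identity modulo $J$ are the $\phi_w$ with $w\in J$, and $g\circ\phi_w=g'$ means $P_g(w)=h$. So the claim is \eqref{eq:newton}.

By uniqueness, these isomorphisms satisfy the cocycle condition. The local lifts glue to a formal log curve with a morphism to $\cD_R$ that agrees with $\iota^*f$ modulo $J$. This morphism is finite, hence algebraic by Grothendieck's existence theorem. Its trace form $P_g'(0)$ divides $t^m$, so it is log \'etale over $R[1/p]$. As a lift of a log morphism, it maps markings to markings with the same multiplicities as $f$. We therefore obtain a cover of $V\times_F\Spec R[1/p]$. Its fiber along $b$ is a disjoint union of markings indexed by $W_b$.

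\step{Conclusion}
The ideal $J$ vanishes at $z=0$ and at $z=z_\sigma$. So the fibers of our family at these two points are $W$ and its conjugate by $\sigma$, with the points over $b$ indexed by $W_b$ in both cases. The scheme $T=\Spec\Cp\langle z\rangle$ is connected. In characteristic $0$ we have $\pi_1(V_{\Cp}\times T)=\pi_1(V_{\Cp})\times\pi_1(T)$ \cite[XIII, 4.6]{SGA1}. A cover that is trivial along $\{b\}\times T$ is therefore constant. Hence the two fibers define the same action on $W_b$, which means that $\rho$ is invariant under $\sigma$.
\end{proof}

\section{The Ramification of the Base}\label{sec:bound}

We return to the setting of Sections~\ref{ssec:hur} and~\ref{sec:moduli} and put $c=c(d)$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:main}
Let $U/F$ be a geometrically connected hyperbolic curve with good reduction, let $n\geq0$ and let $d\geq p$. The field $K$ of Definition~\ref{def:K}, over whose ring of integers $\LH$ is a log smooth compactification of $\Hur_K$, satisfies
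\[
\br(K/F)\leq e\Bigl(\lfloor\log_pd\rfloor+\frac1{p-1}\Bigr)-1 .
\]
\end{theorem}

Theorem A follows. Take $F=\Q_p(\mu_\ell)$, $U=\Pj\setminus\{0,1,\infty\}$ and $n=N-3$, and let $\LH_A$ be the closure of $\Hur_{A,K}$ in $\LH$. It is open and closed because $\LH$ is normal, so Theorem~\ref{thm:smooth} applies to it.

The results of the last section enter through the next lemma.

\begin{lemma}\label{lem:split}
Let $S$ be a connected normal noetherian $F$-scheme. Let $\cV\to S$ be a hyperbolic curve with geometrically connected fibers and a section $b$, and let $V$ be its fiber over an $\Omega$-point. Assume:
\begin{itemize}
\item[$(*)$] every cover of $V$ of depth at most $c$ extends to a cover of $\cV$ that is trivial along $b$.
\end{itemize}
If a cover $\cZ\to\cV$ is trivial along $b$ and its restriction $W\to V$ has depth at most $c$, then the curve $\cZ\to S$ is split.
\end{lemma}

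\begin{proof}
The group $\pi_1(\cV)$ is generated by the images of $\pi_1(V)$ and $b_*\pi_1(S)$ \cite[XIII, \S4]{SGA1}. So restriction to $V$ is fully faithful on covers that are trivial along $b$. Every component of $W$ meets the fiber over $b$, so $\pi_1(S)$ acts trivially on $H^0(W,\Z/\ell)$.

A class in $H^1(W,\Z/\ell)$ is a torsor $W'\to W$, and $W'\to V$ has depth at most $c$ by Lemma~\ref{lem:closed}. Extend $W'$ using $(*)$. By full faithfulness, the group action and the morphism to $W$ extend as well. So the class comes from $\cZ$, and it is invariant under $\pi_1(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After an unramified extension of $F$, there are points $a_1,\dots,a_{n+1}\in U(F)$ whose reductions are distinct and are not cusps. A \emph{coordinate curve} in $X_{i,\Omega}$ is obtained by fixing all coordinates but one at $\Omega$-points. We call a cover of $X_i$ \emph{small} if it is trivial over the $F_c$-point $(a_1,\dots,a_i)$ and has depth at most $c$ on every coordinate curve, for every $\Omega$. We must show that $K\subset F_c$, that is, that $Z_0$ is small.

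\step{Test Families}
For $0\leq i\leq n$ we consider two kinds of morphisms $S\to X_i$. Each comes with a geometric base point of $S$ and a lift $b:S\to X_{i+1}$.
\begin{enumerate}
\item $S=\Spec F_c$ maps to $(a_1,\dots,a_i)$. The base point is $\Spec\Cp$, and the lift has last coordinate $a_{i+1}$.
\item $S=\Spec\Omega\langle s^{-1}t\rangle$ maps by $x=t$ into an open disc $\{|x|<1\}$ of a coordinate curve $V'$, where $s<|p|^c$. The base point is $t=0$. Choose $r<1$ with $s<r|p|^c$. The last coordinate of the lift is a constant point $b\in V'(\Omega)$ outside $\{|x|\leq r\}$.
\end{enumerate}
By definition, a cover of $X_i$ is small exactly if it is trivial over all these $S$.

For each test family, put $\cV=X_{i+1}\times_{X_i}S$. Its fiber $V$ over the base point is a coordinate curve of $X_{i+1}$. Condition $(*)$ holds by Theorem~\ref{thm:arith} in the first case and by Theorem~\ref{thm:geom} in the second. Moreover, every small cover of $X_{i+1}$ is trivial along $b$. In the first case this is part of the definition. In the second case, $b$ maps $S$ into the disc $\{|x|<r\}$ of the coordinate curve $V'\setminus\{b\}$ of $X_{i+1}$, and $s<r|p|^c$.

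\step{The Covers $Z$ and $Z_n$ Are Small}
Take a test family $S\to X_n$ and a point of $Z$ above its base point. This point consists of a cover $W\to V$ of degree $d$, a numbering of its cusps, and a numbering of $H^0\sqcup H^1$ of the associated $S_d$-torsor $\widehat W$. By Lemmas~\ref{lem:degree} and~\ref{lem:closed}, both $W$ and $\widehat W$ have depth at most $c$. By $(*)$, the cover $W$ extends to a cover of $\cV$ that is trivial along $b$. The associated $S_d$-torsor is then trivial along $b$ too. Both are split over $S$ by Lemma~\ref{lem:split}, so both numberings extend over $S$. This gives a section of $Z$ over $S$ through the chosen point. Hence $Z$ is small, and so is $Z_n=\Fr(Z)$.

\step{Descending Induction}
Suppose that $Z_i$ is small, and take a test family $S\to X_{i-1}$. The pullback of $Z_i$ to $\cV$ is trivial along $b$ and has depth at most $c$ on $V$. By Lemma~\ref{lem:split} it is split over $S$. This says that $Z_{i-1}=\Fr(Z_i/X_{i-1})$ is trivial over $S$. Hence $Z_{i-1}$ is small, and finally so is $Z_0$.
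\end{proof}

\section{Example: Simply Branched Covers of $\Pj$}\label{sec:example}

In this section we prove Theorem B. Now $K/\Q_p$ is any finite extension, with uniformizer $\pi$ and maximal tame extension $K^t$. We put $n=N-3$. Let $\mathrm{Adm}_A$ be the coarse space of admissible covers of type $A$ over $K$. It is finite over $\Mbar_{0,N}$ \cite{HM82,Moc95}. We call an admissible cover \emph{maximally degenerate} if its target has $n$ nodes. Every log smooth compactification detects these covers, in the following sense.

\begin{lemma}\label{lem:obstruction}
Suppose that a dense open substack of $\Hur_{A,K}$ has a log smooth compactification $\cX$ over $\OO_K$. Then every maximally degenerate point $\xi\in\mathrm{Adm}_A(\overline K)$ is defined over $K^t$.
\end{lemma}

\begin{proof}
The generic fiber $\cX_K$ is log regular of dimension $n$. By Theorem~\ref{thm:ext}, applied on \'etale charts, the universal target extends to a morphism $\cX_K\to\Mbar_{0,N}$. As $\cX_K$ is normal and $\mathrm{Adm}_A$ is finite over $\Mbar_{0,N}$, the classifying morphism of the interior extends to $\phi:\cX_K\to\mathrm{Adm}_A$.

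\step{A Point of Rank $n$ above $\xi$}
Let $t_1,\dots,t_n$ be cross-ratios that define the $n$ boundary branches of $\Mbar_{0,N}$ at the target of $\xi$. By the local description of admissible covers in \cite{HM82}, the cover $\xi$ deforms over $\overline K[[t_1^{1/a},\dots,t_n^{1/a}]]$ for some $a\geq1$. Give this ring the monomial valuation that is trivial on $\overline K$ and assigns $\Q$-linearly independent positive values to the $t_i$. Its fraction field maps to the generic point of $\mathcal M_{0,N}$, hence to a generic point of $\Hur_{A,\overline K}$, hence to $\cX^\circ$.

By properness, after extending the valued field, the valuation has a center $x$ on $\cX_{\overline K}$, and $\phi(x)=\xi$. The $t_i$ are regular at $x$ and invertible on the interior, so they are sections of $M_{\cX,x}$. Their values are independent, while units have value zero. So $\overline M_{\cX,x}^{gp}$ has rank at least $n$. By log regularity the rank is $n$ and $x$ is closed, so $x\in\cX(\overline K)$.

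\step{Points of Rank $n$ Are Tame}
By properness, $x$ extends to an $\OO_{\overline K}$-point. By Kato's criterion \cite[Theorem 3.5]{Kat89}, its specialization has an \'etale neighborhood $\mathcal W$ with a chart $\N\to P$, $1\mapsto q$, such that
\[
\mathcal W\to\Spec\OO_K[P]/([q]-\pi)
\]
is \'etale and the torsion of $P^{gp}/\Z q$ has order prime to $p$. Here $P^{gp}$ has rank $n+1$. We lift the $\OO_{\overline K}$-point to $\mathcal W$.

Let $P_0\subset P$ be the face of elements that do not vanish at $x$. It contains $q$, and $P^{gp}/P_0^{gp}$ has rank $n$. So $P_0^{gp}/\Z q$ is finite, of some order $m$ prime to $p$. The $m$-th power of the value at $x$ of an element of $P_0$ is thus a power of $\pi$. All other elements of $P$ vanish at $x$. Hence the image of $x$ in the toric model is an $\OO_{K^t}$-point. Since $\OO_{K^t}$ is strictly henselian and $\mathcal W$ is \'etale over the model, $x$ is defined over $K^t$. So is $\xi=\phi(x)$.
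\end{proof}

It remains to find a maximally degenerate cover with enough ramification. For integers $a\geq2$ and $k\geq1$, consider the trinomial cover
\[
\beta(y)=\frac{y^{ak}}{ay^k-a+1}.
\]
It is the composite of $x=y^k$ with $x^a/(ax-a+1)$, whose derivative is $a(a-1)x^{a-1}(x-1)/(ax-a+1)^2$. So $\beta$ has degree $ak$ and is branched only over $0,1,\infty$. It fixes these three points, and it is totally ramified over $0$.

\begin{lemma}\label{lem:degenerate}
Let $A$ describe simply branched covers of degree $d$ and genus $h$, and let $3\leq ak\leq d$. There is a maximally degenerate cover $\xi$ of type $A$ whose field of moduli contains every $\rho\in\overline{\Q}$ with $\beta(\rho)\in\{1,\infty\}$.
\end{lemma}

\begin{proof}
Let $\sigma_0\sigma_1\sigma_\infty=1$ be the monodromy of $\beta$, viewed in $S_{ak}\subset S_d$. All three permutations are nontrivial. Write each of them as a product of the least possible number of transpositions. By the Riemann--Hurwitz formula, this uses $2ak-2$ transpositions. To the factorization of $\sigma_0$, append $(1\,i)(1\,i)$ for each $ak<i\leq d$, and $h$ further pairs $(1\,2)(1\,2)$. We obtain $N=2d+2h-2$ transpositions with product $1$ that generate a transitive group. They define a simply branched cover of genus $h$. Number the preimages of its branch points according to $A$.

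Pinch the loops around the three groups of branch points, omitting a loop that encloses only one point. Then pinch further loops inside the groups until the target is maximally degenerate. Let $\xi$ be the resulting admissible cover, which is defined over $\overline\Q$. Above the central component of the target, it consists of $\beta$ and $d-ak$ trivial sheets.

The component carrying $\beta$ is determined by its degree, and $0$ is its only point above $0$. Every point of $\beta^{-1}(\{1,\infty\})$ is determined by the numbering. Indeed, such a point is either a marking, or a node at which a connected component of the preimage of an outer branch of the target is attached. This subcurve contains markings. It is attached at no other point, because the transpositions in a shortest factorization of a permutation have the same orbits as the permutation.

So the cross-ratio $\rho$ of the four points $0,1,\infty,\rho$ is an invariant of the isomorphism class of $\xi$, compatible with Galois conjugation.
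\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemmas~\ref{lem:obstruction} and~\ref{lem:degenerate}, every such $\rho$ lies in $K^t$. Hence $\br(K/\Q_p)\geq\br(\Q_p(\rho)/\Q_p)$. Put $\nu=\lfloor\log_pd\rfloor$.

\step{The Case $\nu\geq2$}
Take $a=p$ and $k=p^{\nu-1}$, and let $\rho$ be a finite pole of $\beta$. Then $\alpha=1/\rho$ is a root of the Eisenstein polynomial $\Phi=y^k-p/(p-1)$. We have
\[
v(\Phi'(\alpha))=\nu-1+\frac{k-1}k,\qquad v(\alpha-\zeta_p\alpha)=\frac1k+\frac1{p-1}.
\]
By Lemma~\ref{lem:breaks}(2), $\br(\Q_p(\rho)/\Q_p)\geq\nu-1+\frac1{p-1}=c(d)-1$.

\step{The Case $\nu=1$}
Here $2p\leq d<p^2$, so $p$ is odd. Take $a=2p$ and $k=1$. The points of $\beta^{-1}(1)$ are the roots of
\[
\Psi(y)=y^{2p}-2py+2p-1\equiv(y-1)^p(y+1)^p\pmod p .
\]
By Hensel's lemma, $\Psi$ has a monic factor $\Phi\equiv(y+1)^p$ over $\Z_p$. As $\Psi(-1)=4p$, this factor is an Eisenstein polynomial in $y+1$. For a root $\rho$ of $\Phi$ we have
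\[
v(\Phi'(\rho))=v(\Psi'(\rho))=v\bigl(2p(\rho^{2p-1}-1)\bigr)=1 .
\]
So one of the $p-1$ other roots $\rho'$ of $\Phi$ satisfies $v(\rho-\rho')\geq\frac1{p-1}$. By Lemma~\ref{lem:breaks}(2), $\br(\Q_p(\rho)/\Q_p)\geq\frac1{p-1}=c(d)-1$.
\end{proof}

\begin{remark}
For $p=2$ and $4\leq d\leq7$, the cover used above is $\beta(y)=y^4/(2y^2-1)$. It shows that a log smooth compactification of the space of simply branched covers can only exist if $\sqrt2\in K^t$. The field $\Q_2(\sqrt2)$ has break $2$. By Theorem A, no larger break is needed in these degrees, however many branch points there are.
\end{remark}

\end{document}
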